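\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\la{\langle}
\def\ra{\rangle}
\def\e{\varepsilon}
\def\D{{\mathcal D}}
\def\K{{\mathcal K}}
\def\F{{\mathcal F}}
\def\Id{{\rm Id}}
\def\re{{\rm Re}\,}
\def\im{{\rm Im}\,}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}
\title[Inverse scattering for the Benjamin--Ono equation]{On the inverse scattering problem and Tao's gauge transform of the Benjamin--Ono equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the inverse scattering problem for the Benjamin--Ono equation on the line, with no smallness or spectral assumption. The scattering map of Fokas and Ablowitz is shown to be a bijection from the space of real potentials $u$ with $(1+|x|)u\in L^2(\R)$ onto an explicit set of data. The potential is recovered from a linear equation which is uniquely solvable for all data in this set. High frequencies are controlled by approximating the reflection coefficient by the Fourier transform of Tao's gauge transform.
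\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{introduction}

The subject of this paper is the Benjamin--Ono (BO) equation on the line,
\begin{equation}\label{BO}
\partial_t u={\rm H}[\partial_x^2u]-\partial_x(u^2)\,,\qquad x\in\R,\ t\in\R\,.
\end{equation}
The unknown is real valued and ${\rm H}$ is the Fourier multiplier with symbol $-i\,{\rm sign}(\xi)$. The equation goes back to Benjamin \cite{Ben} and Davis \& Acrivos \cite{DA}, as a model for internal waves in deep water. It is globally well-posed in $H^1(\R)$ by Tao \cite{Tao}, and in $H^s(\R)$ for $s>-1/2$ by Killip, Laurens \& Vi\c san \cite{KLV}.

Its inverse scattering theory is much less complete. In 1983, Fokas \& Ablowitz \cite{FA} proposed a formal inverse scattering transform for \eqref{BO}. It was revised for real potentials by Kaup \& Matsuno \cite{KM}, who stressed its logarithmic singularity at zero frequency. Coifman \& Wickerhauser \cite{CW} gave a rigorous theory for small, decaying potentials. For large potentials, Wu \cite{Wu1}, \cite{Wu2} constructed the direct transform, and Sun \cite{Sun} inverted it on the multi-solitons. The general inverse problem was left open (cf.\ \cite{Wu2}, \cite{Sa}). It asks for a description of the set of all scattering data, and for a proof that each of its elements comes from exactly one potential.

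G\'erard's explicit formula \cite{Ge} has since made it possible to study solutions of \eqref{BO} without solving this problem. In particular it led Gassot, G\'erard \& Miller \cite{GGM1} to a proof of soliton resolution; see also \cite{GG}, \cite{PT} and the survey \cite{GGM2}. To our knowledge, the inverse problem itself has remained open. We solve it here in the space
$$
L^{2,1}_r:=\{u\in L^{2,1}\,:\,u\ \text{real valued}\}\,,\qquad L^{2,1}:=\{F\,:\,(1+|x|)F\in L^2(\R)\}\,.
$$

To define the scattering data, set
$$
\la f|h\ra:=\frac1{2\pi}\int_\R f\overline h\,dx\,,\qquad \|f\|:=\la f|f\ra^{1/2}\,,\qquad \widehat f(\xi):=\la f|e^{i\xi x}\ra\,.
$$
Let $\Pi$ be the orthogonal projection of $L^2(\R)$ onto the Hardy space $L^2_+$ of functions whose Fourier transform vanishes for $\xi<0$. For $u\in L^{2,1}_r$, the Lax operator
$$
L_uf:=-i\partial_xf-\Pi[uf]\,,\qquad f\in H^1_+:=H^1(\R)\cap L^2_+\,,
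$$
is a relatively compact perturbation of $-i\partial_x$. It is self-adjoint on $L^2_+$, bounded from below, and has essential spectrum $[0,\infty)$. We also need the operator $Z$ on $L^2_+$ given by
$$
\widehat{Zf}:=\partial_\xi\widehat f\,,\qquad {\rm Dom}(Z):=\{f\in L^2_+\,:\,\widehat f\in H^1(0,\infty)\}=\Pi L^{2,1}\,.
$$
Thus $Z\Pi F=\Pi[-ixF]$ for $F\in L^{2,1}$.

As we recall in Section \ref{Jost}, $L_u$ has finitely many eigenvalues $\lambda_1<\dots<\lambda_N<0$. They are simple, and there are eigenfunctions $\phi_j\in{\rm Dom}(Z)$ with $\|\phi_j\|=1$ and $\la u|\phi_j\ra=|\lambda_j|^{1/2}$. For any $\lambda>0$, the equation
\begin{equation}\label{def m}
m_\lambda(x)=e^{i\lambda x}+\int_0^\infty\frac{\widehat{um_\lambda}(\xi)}{\xi-\lambda+i0}\,e^{i\xi x}d\xi
\end{equation}
has a unique bounded continuous solution, the Jost solution. It satisfies $e^{-i\lambda x}m_\lambda(x)\to1$ as $x\to+\infty$. The {\em scattering map} is
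$$
\Phi(u):=\big(\beta,(\lambda_j,x_j)_{1\le j\le N}\big)\,,\qquad \beta(\lambda):=\la u|m_\lambda\ra\,,\quad x_j:=\re\la iZ\phi_j|\phi_j\ra\,.
$$
These are the data of \cite{FA}: the reflection coefficient there is $2\pi i\beta$, and the phase constants are $-x_j+i/(2|\lambda_j|)$.

\subsection{Characterization of the scattering data}
Let $H^1_0\equiv H^1_0(0,\infty)$ be the space of complex valued $H^1$ functions on $(0,\infty)$ which vanish at $0$. For $a\in\R$ and $\lambda>0$ set
$$
E_a(\lambda):=\frac1{\log\lambda+a-i\pi}\,,\qquad E_\infty(\lambda):=1\,,
$$
and for $a\in\R\cup\{\infty\}$ set $b_a(\lambda):=e^{-\lambda}E_a(\lambda)$. Define
$$
\mathcal B_a:=b_a+H^1_0\quad(a\in\R)\,,\qquad \mathcal B_\infty:=H^1_0\,.
$$
These sets are pairwise disjoint, since functions in $H^1_0$ are $O(\sqrt\lambda)$. Let $\mathfrak S$ be the set of all $\mathbf s=(\beta,(\lambda_j,x_j)_{1\le j\le N})$ such that
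$$
\beta\in\bigcup_{a\in\R\cup\{\infty\}}\mathcal B_a\,,\qquad N\ge0\,,\qquad \lambda_1<\dots<\lambda_N<0\,,\qquad x_j\in\R\,.
$$
We call $\mathbf s$ {\em generic} if $a\in\R$. The coordinates $(a,\beta-b_a,(\lambda_j,x_j)_j)$ identify the set $\mathfrak S_{\rm gen}$ of generic data with a disjoint union, over $N\ge0$, of open subsets of $\R\times H^1_0\times\R^{2N}$. We give it this topology.

\begin{theorem}\label{bijection}
The scattering map takes values in $\mathfrak S$, and
$$
\Phi:L^{2,1}_r\to\mathfrak S
$$
is a bijection. The set $\Phi^{-1}(\mathfrak S_{\rm gen})$ is open and dense in $L^{2,1}_r$, and $\Phi$ maps it homeomorphically onto $\mathfrak S_{\rm gen}$.
\end{theorem}

\begin{remark}
(i) In contrast to \cite{CW} and \cite{Sun}, Theorem \ref{bijection} allows a reflection coefficient of any size together with any number of solitons. No compatibility condition links the two. In particular, solitons can be added to or removed from any potential in $L^{2,1}_r$ without changing $\beta$.

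(ii) The behaviour $\beta(\lambda)\sim1/\log\lambda$ for generic potentials was found in \cite{KM} and proved in \cite{Wu2}. Theorem \ref{bijection} shows that the singularity is described exactly by one real parameter, and that it is the only constraint.

(iii) Theorem \ref{bijection} is the counterpart for \eqref{BO} of the characterization theorems of Deift \& Trubowitz \cite{DT} for KdV and of Zhou \cite{Zh} for NLS.
\end{remark}

\subsection{Reconstruction of the potential}\label{model}
Given $\mathbf s\in\mathfrak S$ with $\beta\in\mathcal B_a$, let $\rho$ be the sum of the Lebesgue measure on $(0,\infty)$ and of unit masses at $\lambda_1,\dots,\lambda_N$. Let $\Lambda$ be multiplication by $\lambda$ on
$$
\K:=L^2(\rho)=L^2(0,\infty)\oplus\C^N\,,
$$
and define $v\in\K$ by $v:=\beta$ on $(0,\infty)$ and $v(\lambda_j):=|\lambda_j|^{1/2}$. Set
$$
\D_0:=H^1_0\oplus\C^N\,,\qquad \D:=\C b_a\oplus\D_0\,,
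$$
where $b_a$ is extended by $0$ at the points $\lambda_j$. We equip $\D$ with the direct sum norm, and note that $v\in\D$. For $f\in\D$, the limit $f(0):=\lim_{\lambda\downarrow0}f(\lambda)$ exists, and it vanishes if $a\in\R$. Moreover, $p_f:=f\overline v/\lambda$ is in $L^1(\rho)$. Indeed, near $0$ it is $O(\lambda^{-1}\log^{-2}\lambda)$ if $a\in\R$, while $\beta/\lambda\in L^2$ by Hardy's inequality if $a=\infty$. Define
\begin{equation}\label{def B}
\ell(f):=f(0)-\int p_f\,d\rho\,,\qquad Bf:=B_0f+v\Big(\frac{f(0)}\lambda+\mathcal C[p_f]\Big)\,.
\end{equation}
Here $B_0f:=f'$ on $(0,\infty)$, and
$$
(B_0f)(\lambda_j):=-\Big(\frac1{2|\lambda_j|}+ix_j\Big)f(\lambda_j)\,,\qquad \mathcal C[p](\lambda):=\int_{s\ne\lambda}\frac{p(s)}{s-\lambda-i0}\,d\rho(s)\,,
$$
where the condition $s\neq\lambda$ only serves to omit an atom.

\begin{theorem}\label{reconstruction}
Let $\mathbf s\in\mathfrak S$ and $u=\Phi^{-1}(\mathbf s)$. Then $B$, with domain $\D$, generates a contraction semigroup on $\K$, and
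\begin{equation}\label{inversion}
\widehat u(\xi)=\ell(e^{\xi B}v)\,,\qquad\forall\,\xi\ge0\,.
\end{equation}
Equivalently, for any $z$ with $\im z>0$, the linear equation $(B+iz)f=-v$ has a unique solution $f\in\D$, and the holomorphic extension of $\Pi u$ is given by $\Pi u(z)=\ell(f)$.
\end{theorem}

\begin{remark}
For $\xi=0$, \eqref{inversion} is the familiar trace formula $\widehat u(0)=N-\int_0^\infty|\beta|^2\,d\lambda/\lambda$. For $\beta=0$ and $N=1$ it gives $\widehat u(\xi)=e^{-\xi/(2|\lambda_1|)-ix_1\xi}$, which is the soliton of speed $2|\lambda_1|$ centered at $x_1$.
\end{remark}

\subsection{High frequency approximation of the reflection coefficient}
On the torus, G\'erard, Kappeler \& Topalov \cite{GKT} discovered that Tao's gauge transform \cite{Tao} approximates the Birkhoff map at high frequencies. The reason is that the Lax eigenfunctions, once their oscillation is removed, converge to the gauge factor, with an error governed by a Hankel operator. We use this idea to control the scattering data at high frequencies. Set
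$$
g_\infty(x):=\exp\Big(-i\int_x^\infty u\,dy\Big)\,,\qquad w(\lambda):=\widehat{u\overline{g_\infty}}(\lambda)\quad(\lambda>0)\,.
$$
Thus $w$ is the Fourier transform of $i\mathcal G(u)$, where $\mathcal G(u):=\Pi[\partial_x\overline{g_\infty}]$ is Tao's gauge transform.

\begin{theorem}\label{high frequency}
Let $u\in L^{2,1}_r$ and $K:=2(1+\|u\|_{L^1})\|u\|$. Then
\begin{equation}\label{beta - w}
|\beta(\lambda)-w(\lambda)|\le\frac K\lambda\,\|w\|_{L^2(\lambda,\infty)}\,,\qquad\forall\,\lambda>K^2\,.
\end{equation}
For any $s\ge0$, one has $u\in H^s(\R)$ if and only if $\lambda^s\beta\in L^2(0,\infty)$.
\end{theorem}

\subsection{Applications}
The three theorems justify the inverse scattering method for \eqref{BO}, with the evolution law predicted in \cite{FA}, for data of any size.

\begin{corollary}\label{flow}
For any $s\ge0$, $\Phi$ is a bijection from $H^s(\R)\cap L^{2,1}_r$ onto $\{\mathbf s\in\mathfrak S:\lambda^s\beta\in L^2\}$. If $u_0\in H^1(\R)\cap L^{2,1}_r$ and $\Phi(u_0)=(\beta,(\lambda_j,x_j)_j)$, then the solution of \eqref{BO} with $u(0)=u_0$ is
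$$
u(t)=\Phi^{-1}\big(e^{it\lambda^2}\beta,\ (\lambda_j,\,x_j-2\lambda_jt)_j\big)\,,\qquad\forall\,t\in\R\,.
$$
\end{corollary}

\subsection{Comments}
(i) Much of Section \ref{Jost} has antecedents in the direct theory. The identity of Lemma \ref{eigenvalues} and the finiteness of $N$ are due to Wu \cite{Wu1}. The relation of Lemma \ref{derivative} comes from \cite{FA}. It is proved in \cite{Wu2}, along with leading order asymptotics at low and high frequencies. The distorted Fourier transform of $L_u$ is also used in \cite{GGM1}. We give proofs, because we need these facts under the sole assumption $u\in L^{2,1}_r$ and in a precise form.

(ii) The idea of recovering the potential from the shift, written in the spectral representation of $L_u$, is taken from \cite{GK} and \cite{Sun}. The operator $iZ$ is the one in the explicit formula of \cite{Ge}. The use of asymptotic stability to realize abstract spectral data is modelled on the inverse theory of Hankel operators \cite{MPT}. The main new points are the exact description of $\beta$ and of the domain of $Z$ at zero frequency, and the proof that every element of $\mathfrak S$ is attained.

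(iii) We make no claim about potentials which decay more slowly, nor about the continuity of $\Phi$ at nongeneric potentials.

\subsection{Organization of the paper. Notations}
Section \ref{Jost} studies the Jost solutions and proves Theorem \ref{high frequency}. In Section \ref{inverse} we attach a potential to every $\mathbf s\in\mathfrak S$. Theorems \ref{bijection} and \ref{reconstruction} are proved in Section \ref{proofs}, and Corollary \ref{flow} in Section \ref{dynamics}. Appendix \ref{Hardy} contains a lemma on a singular differential equation.

For $f\in{\rm Dom}(Z)$, $\widehat f(0)$ means the limit from the right. Integration by parts gives
\begin{equation}\label{Green}
\la Zf|h\ra+\la f|Zh\ra=-\widehat f(0)\overline{\widehat h(0)}\,,\qquad f,h\in{\rm Dom}(Z)\,.
\end{equation}
The inner product and the norm of $\K$ are written $\la\cdot|\cdot\ra_\rho$ and $\|\cdot\|_\rho$. The logarithm is the principal one. In error terms, $\e\in(0,1)$ is an absolute constant, which may be decreased finitely many times.

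\section{Jost solutions and proof of Theorem \ref{high frequency}}\label{Jost}

Throughout this section, $u\in L^{2,1}_r$.

\begin{lemma}\label{eigenvalues}
Every eigenvalue $\mu$ of $L_u$ is negative and simple. An eigenfunction $\phi$ with $\|\phi\|=1$ belongs to ${\rm Dom}(Z)$ and satisfies $|\la u|\phi\ra|^2=|\mu|$.
\end{lemma}

\begin{proof}
Since $\phi$ is bounded, $F:=u\phi\in L^{2,1}$. Hence $\widehat F\in H^1(\R)$, and $(\xi-\mu)\widehat\phi=\widehat F$ for $\xi>0$. For $\eta>0$, the identity $\la F|e^{i\eta x}\phi\ra=\la e^{-i\eta x}\phi|F\ra$ becomes, on the Fourier side,
$$
\eta\int_0^\infty\widehat\phi(\xi+\eta)\overline{\widehat\phi(\xi)}\,d\xi=\int_0^\eta\widehat\phi(\xi)\overline{\widehat F(\xi-\eta)}\,d\xi\,.
$$
The left side is $\eta+o(\eta)$ as $\eta\to0$. If $\mu=0$, then $\widehat F(0)=0$, so $\widehat F(\xi)=O(|\xi|^{1/2})$. The right side is then $o(\eta)$, which is impossible. If $\mu\ne0$, then $\widehat\phi$ is continuous at $0$ with $\widehat\phi(0)=-\widehat F(0)/\mu$, and we obtain $|\widehat F(0)|^2=-\mu$. So $\mu<0$, and $\widehat\phi=\widehat F/(\xi-\mu)\in H^1(0,\infty)$. As $\widehat F(0)=\la\phi|u\ra$, no eigenfunction is orthogonal to $u$, and therefore $\mu$ is simple.
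\end{proof}

Let $X$ be the Banach space of continuous functions $f$ with $(1+|x|)^{-1/8}f$ bounded. Let $Y$ be the space of $F$ with $(1+|x|)^{1/8}F\in L^1\cap L^2$. Then $L^{2,1}\subset Y$, multiplication by $u$ is bounded from $X$ to $Y$, and $\la\cdot|\cdot\ra$ is continuous on $Y\times X$. Denote by $\Omega$ the set $\C\setminus[0,\infty)$ together with the two banks $\lambda\pm i0$, $\lambda>0$, of the cut. Define
$$
R_0(z)F(x):=\int_0^\infty\frac{\widehat F(\xi)e^{i\xi x}}{\xi-z}\,d\xi\,,\qquad A_zf:=R_0(z)[uf]\,.
$$
The rank one operator $F\mapsto\widehat F(\xi)e^{i\xi x}$ from $Y$ to $X$ is $\frac18$-H\"older continuous in $\xi$. By the Cauchy--Schwarz inequality, the part $\xi>\Xi$ of the integral has norm $O(\Xi^{-1/2})$, locally uniformly in $z$. The Plemelj--Privalov theorem therefore shows that $R_0(z):Y\to X$ is compact and depends continuously on $z\in\Omega$ in norm. It also gives
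\begin{equation}\label{Plemelj}
\im\la R_0(\lambda\pm i0)F|F\ra=\pm\pi|\widehat F(\lambda)|^2\,,
\end{equation}
and, in operator norm as $z\to0$,
\begin{equation}\label{R0 at 0}
R_0(z)F=-\log(-z)\widehat F(0)+R_{00}F+O(|z|^\e)\,.
\end{equation}
Here $R_{00}F:=\int_0^\infty\big(\widehat F(\xi)e^{i\xi x}-\widehat F(0)1_{\xi<1}\big)\,d\xi/\xi$. The operator $R_{00}$ is compact and $\la R_{00}F|F\ra$ is real. Set
$$
Tf:=f-R_{00}[uf]+i\la f|u\ra1\,.
$$

\begin{lemma}\label{invertible}
The operator $T$ is invertible on $X$. So is $\Id-A_z$, for any $z\in\Omega$ which is not an eigenvalue of $L_u$.
\end{lemma}

\begin{proof}
By the Fredholm alternative it suffices to prove injectivity. If $z\notin[0,\infty)$ and $f=A_zf$, then $f\in H^1_+$ and $L_uf=zf$, so $f=0$.

Now suppose that either $f=A_{\lambda\pm i0}f$ with $\lambda>0$, or $Tf=0$, in which case we put $\lambda:=0$. Pair the equation with $F:=uf$ and take imaginary parts. Since $\la f|F\ra$ is real, we get $\widehat F(\lambda)=0$. Hence $f=\int_0^\infty(\xi-\lambda)^{-1}\widehat F(\xi)e^{i\xi x}d\xi$, and the integral converges absolutely. So $f$ is bounded and $\widehat F\in H^1(\R)$. By Hardy's inequality, $f\in H^1_+$. Then $L_uf=\lambda f$, and $f=0$ by Lemma \ref{eigenvalues}.
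\end{proof}

For $z$ as in Lemma \ref{invertible}, put $R(z):=(\Id-A_z)^{-1}R_0(z)$. This operator from $Y$ to $X$ is continuous in $z$, and it equals $(L_u-z)^{-1}\Pi$ off the cut. Consequently $\la R(z)F|G\ra=\la F|R(\overline z)G\ra$ up to the cut. Define
\begin{align*}
m_\lambda&:=(\Id-A_{\lambda-i0})^{-1}e^{i\lambda x}=e^{i\lambda x}+R(\lambda-i0)[ue^{i\lambda x}]\,,\\
M_z&:=(\Id-A_z)^{-1}1=1+R(z)u\,,
\end{align*}
and, for $F\in Y$,
\begin{equation}\label{def C}
\widetilde F(\lambda):=\la F|m_\lambda\ra\,,\qquad C_F(z):=\la F|M_{\overline z}\ra=\widehat F(0)+\la R(z)F|u\ra\,.
\end{equation}
In particular $\widetilde u=\beta$. We write $C_F^+(\lambda):=C_F(\lambda+i0)$.

Subtracting the negative frequencies from the resolvent of $-i\partial_x$ on $L^2(\R)$ gives
\begin{equation}\label{splitting}
\begin{aligned}
R_0(\lambda-i0)F&=-i\int_x^\infty e^{i\lambda(x-y)}F(y)\,dy-Q_\lambda F\,,\\
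Q_\lambda F&:=\int_{-\infty}^0\frac{\widehat F(\xi)e^{i\xi x}}{\xi-\lambda}\,d\xi\,.
\end{aligned}
\end{equation}
With $\Pi_-:=\Id-\Pi$, one has
\begin{equation}\label{est Q}
\|Q_\lambda F\|_{L^\infty}\le\lambda^{-1/2}\|\Pi_-F\|\,,\qquad\|Q_\lambda F\|\le\lambda^{-1}\|\Pi_-F\|\,.
\end{equation}
So $m_\lambda$ is bounded. It is the Jost solution of \eqref{def m}, and its behaviour at $+\infty$ follows from \eqref{splitting} and the Riemann--Lebesgue lemma.

The first term in \eqref{splitting} does not become small as $\lambda\to\infty$. Following \cite{GKT}, we remove it by means of the gauge factor.

\begin{lemma}\label{gauge}
For $\lambda>K^2$, both $m_\lambda$ and $M_{\lambda-i0}$ are bounded by $2(1+\|u\|_{L^1})$, and \eqref{beta - w} holds.
\end{lemma}

\begin{proof}
Write $A_{\lambda-i0}=V-Q_\lambda u$, where $Vf:=-i\int_x^\infty e^{i\lambda(x-y)}uf\,dy$. Since $g_\infty'=iug_\infty$, the operator $\Id-V$ is invertible on the bounded continuous functions, with
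\begin{equation}\label{inverse V}
(\Id-V)^{-1}f=f-ig_\infty(x)\int_x^\infty e^{i\lambda(x-y)}\,\overline{g_\infty}\,uf\,dy\,.
\end{equation}
This inverse has norm at most $1+\|u\|_{L^1}$, and it maps $e^{i\lambda x}$ to $e^{i\lambda x}g_\infty$. By \eqref{est Q}, $(\Id-V)^{-1}Q_\lambda u$ has norm at most $1/2$ for $\lambda>K^2$. This proves the two bounds.

Next, $h:=m_\lambda-e^{i\lambda x}g_\infty$ equals $-(\Id-V)^{-1}Q_\lambda[um_\lambda]$. Hence $\|u\|\,\|h\|_{L^\infty}\le\frac12\|\Pi_-[um_\lambda]\|$. Since $u$ is real, $\|\Pi_-[ue^{i\lambda x}g_\infty]\|=\|w\|_{L^2(\lambda,\infty)}$. It follows that
$$
\|\Pi_-[um_\lambda]\|\le2\|w\|_{L^2(\lambda,\infty)}\,.
$$
Finally, $\beta(\lambda)-w(\lambda)=\la u|h\ra$, and by \eqref{inverse V},
$$
|\la u|h\ra|\le(1+\|u\|_{L^1})\,\|u\|\,\|Q_\lambda[um_\lambda]\|\,.
$$
The second estimate in \eqref{est Q} now yields \eqref{beta - w}.
\end{proof}

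The next lemma is the continuous analogue of the telescoping sum by which \cite{GKT} passes from the eigenfunctions to the gauge factor.

\begin{lemma}\label{derivative}
The map $\lambda\mapsto n_\lambda:=e^{-i\lambda x}m_\lambda\in X$ is $C^1$ on $(0,\infty)$, and
$$
\partial_\lambda n_\lambda=-\lambda^{-1}\,\overline{\beta(\lambda)}\,e^{-i\lambda x}M_{\lambda-i0}\,.
$$
\end{lemma}

\begin{proof}
We have $(\Id-\widetilde A_\lambda)n_\lambda=1$, where by \eqref{splitting}
$$
\widetilde A_\lambda n:=e^{-i\lambda x}A_{\lambda-i0}[e^{i\lambda x}n]=-i\int_x^\infty un\,dy-\int_{-\infty}^{-\lambda}\frac{\widehat{un}(\xi)}\xi\,e^{i\xi x}d\xi\,.
$$
This operator is $C^1$ in norm, with derivative $n\mapsto-\lambda^{-1}\widehat{un}(-\lambda)e^{-i\lambda x}$. To conclude, note that $\widehat{un_\lambda}(-\lambda)=\overline{\beta(\lambda)}$ and $(\Id-\widetilde A_\lambda)^{-1}e^{-i\lambda x}=e^{-i\lambda x}M_{\lambda-i0}$.
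\end{proof}

\begin{lemma}\label{low}
The operator $L_u$ has finitely many eigenvalues. There are $a\in\R\cup\{\infty\}$ and a linear form $F\mapsto\kappa_F$ on $Y$ such that, as $\lambda\downarrow0$,
\begin{equation}\label{low expansion}
\widetilde F(\lambda)=\kappa_FE_a(\lambda)+O(\lambda^\e)\,,\qquad C_F^+(\lambda)=\kappa_FE_a(\lambda)+O(\lambda^\e)\,,
\end{equation}
and $C_F(z)\to\widetilde F(0)$ as $z\to0$ in $\Omega$. One has $\kappa_u=1$ if $a\in\R$, and $\kappa_u=0$ if $a=\infty$.

The set of $u$ with $a\in\R$ is open and dense. On this set $a$ is continuous, and the remainders in \eqref{low expansion} and the distance from the eigenvalues to $0$ are controlled locally uniformly in $u$.
\end{lemma}

\begin{proof}
Let $\tau:=\log(-z)-i$. By \eqref{R0 at 0},
$$
\Id-A_z=T_z+\tau\la\,\cdot\,|u\ra1\,,\qquad T_z=T+O(|z|^\e)\,.
$$
For small $z$, set $\psi_z:=T_z^{-1}1$ and $d_z:=\la\psi_z|u\ra$. These differ by $O(|z|^\e)$ from $\psi_0:=T^{-1}1$ and $d_0:=\la\psi_0|u\ra$. As $z\to0$, $|1+\tau d_z|$ tends to $\infty$ if $d_0\ne0$, and to $1$ if $d_0=0$. Hence $\Id-A_z$ is invertible for small $z$, and
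$$
(\Id-A_z)^{-1}f=T_z^{-1}f-\frac{\tau\la T_z^{-1}f|u\ra}{1+\tau d_z}\,\psi_z\,,\qquad M_z=\frac{\psi_z}{1+\tau d_z}\,.
$$
In particular there are no eigenvalues near $0$, so their number is finite. The inverse has norm $O(|\tau|)$, and $\|e^{i\lambda x}-1\|_X=O(\lambda^{1/8})$. Thus $m_\lambda=M_{\lambda-i0}+O(\lambda^\e)$ in $X$.

If $d_0=0$, set $a:=\infty$. Then $M_z=\psi_0+O(|z|^\e)$, and we take $\kappa_F:=\la F|\psi_0\ra$. If $d_0\ne0$, set $a:=1/d_0-i$. Then
$$
M_z=\frac{\psi_0/d_0+O(|z|^\e)}{\log(-z)+a+O(|z|^\e)}\,,\qquad\la M_z|u\ra=\frac1{\log(-z)+a+O(|z|^\e)}\,.
$$
Since $\la M_z|u\ra$ is real for $z<0$, the number $a$ is real, and we take $\kappa_F:=\la F|\psi_0/d_0\ra$. In both cases the stated asymptotics follow.

Finally, $T$ is a continuous affine function of $u$ and is always invertible. So $d_0$ is real analytic on $L^{2,1}_r$. It is not identically zero, because $d_0=\widehat u(0)+O(\|u\|_{L^{2,1}}^2)$ near $u=0$. Hence $\{d_0\ne0\}$ is open and dense, and the estimates above are locally uniform on it.
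\end{proof}

By Lemmas \ref{gauge} and \ref{low}, the continuous functions $\widetilde F$ and $C_F^+$ are bounded on $(0,\infty)$. Define $\rho$, $\K$, $\Lambda$ and $v$ from $\Phi(u)$ as in Section \ref{model}, and put $\widetilde F(\lambda_j):=\la F|\phi_j\ra$.

\begin{proposition}\label{unitary}
The map $\Pi F\mapsto\widetilde F$, $F\in Y$, extends to a unitary operator $\F:L^2_+\to\K$, with $\F L_u\F^{-1}=\Lambda$ and $\F\Pi u=v$.
\end{proposition}

\begin{proof}
Let $F\in Y$ and $G:=F+uR(\lambda+i0)F$. Then $R(\lambda+i0)F=R_0(\lambda+i0)G$ and $\widehat G(\lambda)=\la F|m_\lambda\ra$. Since $u$ is real, \eqref{Plemelj} gives
$$
\im\la R(\lambda+i0)F|F\ra=\im\la R_0(\lambda+i0)G|G\ra=\pi|\widetilde F(\lambda)|^2\,.
$$
By Stone's formula, and because $0$ is not an eigenvalue, the spectral measure of $\Pi F$ is $|\widetilde F|^2d\rho$. So $\F$ is a well defined isometry, and by polarization it intertwines bounded functions of $L_u$ with those of $\Lambda$. Its range is therefore of the form $L^2(S,\rho)$ for a Borel set $S$, which contains the $\lambda_j$. For any $\lambda>0$ we have $m_\lambda\ne0$, so some continuous function $\widetilde F$ does not vanish near $\lambda$. Hence $S$ has full measure.
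\end{proof}

\begin{proof}[Proof of Theorem \ref{high frequency}]
Estimate \eqref{beta - w} is part of Lemma \ref{gauge}. For $\lambda>4K^2$ it implies $\|\beta-w\|_{L^2(\lambda,\infty)}\le\frac12\|w\|_{L^2(\lambda,\infty)}$. So the $L^2$ tails of $\beta$ and $w$ are comparable. By Fubini's theorem, $\lambda^s\beta\in L^2$ if and only if $\Pi[u\overline{g_\infty}]\in H^s$.

If $g_\infty'\in H^\sigma$ with $\sigma\ge0$, then $g_\infty\in C_b^\infty+H^{\sigma+1}$. Hence $g_\infty$ and $\overline{g_\infty}$ are multipliers of $H^r$ for $0\le r\le\sigma+1$. Starting from $g_\infty'=iug_\infty\in L^2$ and iterating, we see that $u\in H^\sigma$ implies $g_\infty'\in H^\sigma$ and $u\overline{g_\infty}\in H^\sigma$. This proves one implication.

Conversely, assume that $\Pi[u\overline{g_\infty}]\in H^s$ and that $u\in H^\sigma$ for some $\sigma\ge0$. Write
$$
\Pi u=\Pi\big[g_\infty\Pi[u\overline{g_\infty}]\big]+\Pi\big[g_\infty\Pi_-[u\overline{g_\infty}]\big]\,.
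$$
The first term lies in $H^{\min(s,\sigma+1)}$. The second is in $L^2$, and its Fourier transform at $\xi>1$ is bounded by $\|u\|\,\|\widehat{g_\infty}\|_{L^2(\xi,\infty)}$. It therefore lies in $H^{\sigma+1/2}$. Since $u$ is real, $u\in H^{\min(s,\sigma+1/2)}$. Finitely many steps, starting from $\sigma=0$, give $u\in H^s$.
\end{proof}

\section{Construction of a potential from scattering data}\label{inverse}

In this section $\mathbf s\in\mathfrak S$ is arbitrary, and we use the notation of Section \ref{model}. The operator $\mathcal C$ is bounded and skew-adjoint on $\K$: its block on $L^2(0,\infty)$ is $2\pi i$ times the compression of a Riesz projection, and the other blocks have the real antisymmetric kernel $1/(s-\lambda)$. For $p,\lambda p\in L^1(\rho)$ one has
\begin{equation}\label{C lambda}
\mathcal C[\lambda p]=\lambda\,\mathcal C[p]+\int p\,d\rho-p\,1_{\lambda<0}\,.
\end{equation}

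\begin{lemma}\label{properties B}
(i) The operator $B:\D\to\K$ is bounded. Moreover, $B-1$ is Fredholm of index $0$ and $B+1$ is Fredholm of index $1$.

(ii) For any $f\in\D$, $2\,\re\la Bf|f\ra_\rho=-|\ell(f)|^2$.

(iii) If $f\in\D$ and $\Lambda f\in\D$, then
$$
B\Lambda f-\Lambda Bf=f-\ell(f)v\,,\qquad\ell(\Lambda f)=-\la f|v\ra_\rho\,.
$$
\end{lemma}

\begin{proof}
(i) The function $\beta$ is continuous and tends to $0$ at $0$ and at $\infty$. By Hardy's inequality and Rellich's theorem, $f\mapsto p_f$ is compact from $\D_0$ to $\K$. Hence the restriction of $B\mp1$ to $\D_0$ is a compact perturbation of $(\partial_\lambda\mp1)\oplus\Id$. As maps from $H^1_0$ to $L^2$, $\partial_\lambda-1$ has index $-1$ and $\partial_\lambda+1$ has index $0$. Since $\D_0$ has codimension one in $\D$, it remains to check that $Bb_a\in\K$.

For $a=\infty$ this follows from $\beta/\lambda\in L^2$. For $a\in\R$, Cauchy's formula on a keyhole contour gives
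$$
\frac1{z(\log(-z)+a)}-\frac1{z+e^{-a}}=\int_0^\infty\frac{|E_a(s)|^2}{s(s-z)}\,ds\,,
$$
because $E_a-\overline{E_a}=2\pi i|E_a|^2$. The function $r:=(b_a\overline\beta-|E_a|^2)/\lambda$, extended by $0$ at the $\lambda_j$, belongs to $\K$. Using $b_a'=-b_a-b_aE_a/\lambda$, we find on $(0,\infty)$
\begin{equation}\label{B b_a}
Bb_a=-b_a+\frac{\beta-b_a}\lambda\,E_a+\beta\Big(\mathcal C[r]-\frac1{\lambda+e^{-a}}\Big)\,.
\end{equation}
Each term on the right is in $L^2(0,\infty)$.

(ii) Write $p:=p_f$, so that $v\overline f=\lambda\overline p$ and $|p(\lambda_j)|^2=|f(\lambda_j)|^2/|\lambda_j|$. Assume first that $a=\infty$. Then $p,\lambda p\in\K$, and \eqref{C lambda} together with the skew-adjointness of $\mathcal C$ gives
\begin{equation}\label{quadratic}
2\,\re\la\mathcal C[p]|\lambda p\ra_\rho=-\Big|\int p\,d\rho\Big|^2+\sum_j|p(\lambda_j)|^2\,.
\end{equation}
Furthermore,
$$
2\,\re\la B_0f|f\ra_\rho=-|f(0)|^2-\sum_j|p(\lambda_j)|^2\,,\qquad\la f(0)v/\lambda\,|f\ra_\rho=f(0)\int\overline p\,d\rho\,.
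$$
Adding the three contributions gives $-|\ell(f)|^2$.

If $a\in\R$, then $f(0)=0$. We compute the integral defining $\la Bf|f\ra_\rho$ on the complement of $(0,\delta)$ and let $\delta\to0$. The boundary term $-|f(\delta)|^2$ tends to $0$. Identity \eqref{quadratic} applies to $p_\delta:=p-p1_{(0,\delta)}$. It remains to estimate $\la\mathcal C[p-p_\delta]|\lambda p_\delta\ra_\rho$, which is bounded by
$$
\int_0^\delta\int\Big|\frac\lambda{\lambda-s}\Big|\,|p_\delta(\lambda)|\,|p(s)|\,d\rho(\lambda)\,ds\,.
$$
Outside the square $\delta/2<s<\delta<\lambda<2\delta$, one has $|\lambda/(\lambda-s)|\le2$, and the contribution tends to $0$ since $p\in L^1(\rho)$. On the square, $|p|=O(\delta^{-1}\log^{-2}\delta)$, and the contribution is $O(\log^{-4}\delta)$.

(iii) We have $(\Lambda f)(0)=0$ and $p_{\Lambda f}=\lambda p_f$. Both identities then follow from \eqref{def B} and \eqref{C lambda}. At the atoms one uses $-v(\lambda_j)p_f(\lambda_j)=f(\lambda_j)$.
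\end{proof}

By (ii), $B-1$ is injective, and so by (i) it is an isomorphism from $\D$ onto $\K$. Hence the norm of $\D$ is equivalent to the graph norm of $B$. By the Lumer--Phillips theorem, $B$ generates a contraction semigroup. For $f\in\D$, set
$$
Wf(\xi):=\ell(e^{\xi B}f)\,,\qquad\xi\ge0\,.
$$
Integrating (ii) gives
\begin{equation}\label{energy}
\int_0^\xi|Wf|^2\,ds=\|f\|_\rho^2-\|e^{\xi B}f\|_\rho^2\,.
\end{equation}

\begin{proposition}\label{realization}
There exist $u\in L^{2,1}_r$ and a unitary operator $\mathcal W:\K\to L^2_+$ such that
$$
\mathcal W\Lambda\mathcal W^{-1}=L_u\,,\qquad\mathcal WB\mathcal W^{-1}=Z\,,\qquad\mathcal Wv=\Pi u\,,
$$
and $\widehat{\mathcal Wf}=Wf$ on $[0,\infty)$ for any $f\in\D$. In particular, $u$ is given by \eqref{inversion}.
\end{proposition}

\begin{proof}
{\em Step 1: the semigroup and $\Lambda$.} Fix $c>0$ with $\Lambda+c\ge1$ and let $J:=(\Lambda+c)^{-1}$. Since $\lambda b_a\in H^1_0$, $J$ maps $\D$ boundedly into itself. Lemma \ref{properties B}(iii), applied to $Jy$, gives
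\begin{equation}\label{JB}
JBy=BJy+J^2y-\ell(Jy)Jv\,,\qquad\forall\,y\in\D\,.
\end{equation}
Let $f\in\D$, $h:=Jf$ and $h_\xi:=e^{\xi B}h$. Define
\begin{equation}\label{def y}
y_\xi:=e^{\xi B}f-\xi h_\xi+\int_0^\xi\ell(h_s)\,e^{(\xi-s)B}v\,ds\,.
\end{equation}
We claim that
\begin{equation}\label{claim}
h_\xi=Jy_\xi\,,\qquad\forall\,\xi\ge0\,.
\end{equation}
As $f,h,v\in\D$, the curve $y_\xi$ is continuous in $\D$ and $C^1$ in $\K$, with $\partial_\xi y_\xi=By_\xi-h_\xi+\ell(h_\xi)v$. By \eqref{JB}, $q:=Jy_\xi-h_\xi$ satisfies
$$
\partial_\xi q=Bq+Jq-\ell(q)Jv\,,\qquad q|_{\xi=0}=0\,.
$$
Lemma \ref{properties B}(ii) then yields
$$
\partial_\xi\|q\|_\rho^2\le-|\ell(q)|^2+2\|q\|_\rho^2+2|\ell(q)|\,\|v\|_\rho\|q\|_\rho\le(2+\|v\|_\rho^2)\,\|q\|_\rho^2\,.
$$
Hence $q=0$, which is \eqref{claim}.

{\em Step 2: $W$ is an isometry.} By \eqref{claim}, $\la y_\xi|h_\xi\ra_\rho\ge0$. Inserting \eqref{def y} and using \eqref{energy}, we get
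$$
\xi\|h_\xi\|_\rho^2\le\big(\|f\|_\rho+\sqrt\xi\,\|h\|_\rho\|v\|_\rho\big)\|h\|_\rho\,.
$$
Thus $h_\xi\to0$ as $\xi\to\infty$. Since $J\D$ is dense in $\K$, the semigroup tends to $0$ strongly. By \eqref{energy}, $W$ extends to an isometry from $\K$ to $L^2(0,\infty)$. It intertwines $e^{\xi B}$ with left translation by $\xi$. In particular, for $f\in\D$ one has $Wf\in H^1(0,\infty)$ and $(Wf)'=WBf$.

{\em Step 3: $W$ is onto.} If $(B+1)f=0$ and $\ell(f)=0$, then $f=0$ by Lemma \ref{properties B}(ii). So the kernel of $B+1$ has dimension at most one. As the index is $1$, this kernel is spanned by some $f_0\ne0$, and $B+1$ is onto. Choose $f_n\in\D$ with $(B+1)f_{n}=f_{n-1}$ for $n\ge1$. Then $Wf_n$ is $e^{-\xi}$ times a polynomial of degree exactly $n$. These functions span a dense subspace of $L^2(0,\infty)$, so $W$ is unitary. Let $\mathcal Wf\in L^2_+$ be the function with Fourier transform $Wf$. The operator $\mathcal W$ intertwines the two semigroups, and hence their generators $B$ and $Z$.

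{\em Step 4: the potential.} The function $k:=Wv$ belongs to $H^1(0,\infty)$, and $k(0)=\ell(v)=-\int|v|^2d\rho/\lambda$ is real. Setting $k(-\xi):=\overline{k(\xi)}$ therefore produces an element of $H^1(\R)$. It is the Fourier transform of some $u\in L^{2,1}_r$, and $\Pi u=\mathcal Wv$.

We now compute $\ell(y_\xi)$ in two ways. By \eqref{def y},
$$
\ell(y_\xi)=Wf(\xi)-\xi\,Wh(\xi)+\int_0^\xi k(\xi-s)Wh(s)\,ds\,.
$$
By \eqref{claim}, Lemma \ref{properties B}(iii) and Step 2,
$$
\ell(y_\xi)=c\,\ell(h_\xi)-\la h_\xi|v\ra_\rho=c\,Wh(\xi)-\int_\xi^\infty k(\xi-s)Wh(s)\,ds\,.
$$
Hence
$$
Wf(\xi)=(\xi+c)Wh(\xi)-\int_0^\infty\widehat u(\xi-s)Wh(s)\,ds\,.
$$
We test this identity against functions in $L^2_+$ with compactly supported Fourier transform. They form a core of the self-adjoint operator $L_u$. It follows that $\mathcal Wh\in H^1_+$ and $(L_u+c)\mathcal WJf=\mathcal Wf$. Since $L_u$ is closed, this extends to all $f\in\K$. So $L_u$ extends the self-adjoint operator $\mathcal W\Lambda\mathcal W^{-1}$, and the two coincide.
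\end{proof}

\section{Proofs of Theorem \ref{bijection} and Theorem \ref{reconstruction}}\label{proofs}

We first show that the scattering data of any potential lie in $\mathfrak S$, and that $\F$ transforms $Z$ into $B$.

\begin{proposition}\label{direct}
Let $u\in L^{2,1}_r$ and let $a$ be given by Lemma \ref{low}. Then $\beta\in\mathcal B_a$, so that $\Phi(u)\in\mathfrak S$. With $B$ and $\ell$ built from $\Phi(u)$, one has $\F Z\F^{-1}=B$, and $\ell(\F f)=\widehat f(0)$ for any $f\in{\rm Dom}(Z)$.
\end{proposition}

\begin{proof}
Let $F\in L^{2,1}$ and $f:=\Pi F$.

{\em Step 1: two differential equations.} On $(0,\infty)$ we have
\begin{equation}\label{ODE 1}
\widetilde F\,'+\frac\beta\lambda\,C_F^+=\F Zf\,.
\end{equation}
For Schwartz functions $F$, this follows by differentiating $\widetilde F=\la e^{-i\lambda x}F|n_\lambda\ra$ with Lemma \ref{derivative}. By density it holds for all $F\in L^{2,1}$, in the sense of distributions.

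Next let $\im z>0$ and $y:=R(z)F$. Then $uy\in L^{2,1}$, and for $\xi>0$
$$
(\xi-z)\widehat y(\xi)=\widehat F(\xi)+\int_0^\infty\widehat u(\xi-\eta)\widehat y(\eta)\,d\eta\,.
$$
Hence $y\in{\rm Dom}(Z)$ and $\widehat y(0)=-C_F(z)/z$. Differentiating in $\xi$ and integrating by parts in $\eta$ shows that $Zy\in H^1_+$ and
\begin{equation}\label{commutator}
(L_u-z)Zy=Zf-y+\widehat y(0)\,\Pi u\,.
\end{equation}
Apply $(L_u-z)^{-1}$, take the inner product with $\Pi u$, and use \eqref{Green} on the left side. Since $C_F'(z)=\la(L_u-z)^{-1}y|\Pi u\ra$, the result is
$$
C_F'+\frac{C_uC_F}z=P_F(z):=\int\frac{(\F Zf)\,\overline v+\widetilde F\,\overline{\F Z\Pi u}}{s-z}\,d\rho(s)\,.
$$
The numerator belongs to $\K$, because $v$ and $\widetilde F$ are bounded. So $P_F(\cdot+i\delta)$ has a limit $P_F^+$ in $L^2(0,1)$ as $\delta\downarrow0$, and on $(0,1)$
\begin{equation}\label{ODE 2}
(C_F^+)'+\frac{C_u^+}\lambda\,C_F^+=P_F^+\,.
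\end{equation}

{\em Step 2: $\beta\in\mathcal B_a$ and $\widetilde F\in\D$.} The function $C_F^+$ is bounded at infinity by Lemma \ref{gauge}. Hence \eqref{ODE 1} shows that $\widetilde F$, and in particular $\beta$, belongs to $H^1(1,\infty)$. On $(0,1)$ we use Lemma \ref{singular ODE}. Its growth hypothesis is supplied by \eqref{low expansion}, which also shows that $C_u^+(\lambda)\to0$ as $\lambda\downarrow0$.

Let $a=\infty$. Lemma \ref{singular ODE}, applied to \eqref{ODE 1} with $F=u$, gives $\beta\in H^1_0$. Then $\beta/\lambda\in L^2$, and \eqref{ODE 1} gives $\widetilde F\in H^1(0,\infty)$ for every $F$. This says that $\widetilde F\in\D$.

Let $a\in\R$, and put $y_1:=C_u^+-E_a$ and $y_2:=\beta-E_a$. Since $E_a'=-E_a^2/\lambda$, equations \eqref{ODE 2} and \eqref{ODE 1} with $F=u$ become
\begin{equation}\label{y1 y2}
y_1'+\frac{C_u^++E_a}\lambda\,y_1=P_u^+\,,\qquad y_2'+\frac{C_u^+}\lambda\,y_2=\F Z\Pi u-E_a\frac{y_1}\lambda\,.
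\end{equation}
Lemma \ref{singular ODE} gives first $y_1/\lambda\in L^2(0,1)$, and then $y_2\in H^1(0,1)$ with $y_2(0)=0$. Hence $\beta\in\mathcal B_a$. For general $F$ we subtract $\kappa_Fu$, and so may assume that $\kappa_F=0$. Lemma \ref{singular ODE}, applied to \eqref{ODE 2}, gives $C_F^+/\lambda\in L^2(0,1)$. Then $\widetilde F\in\D_0$ by \eqref{ODE 1} and \eqref{low expansion}.

{\em Step 3: identification of $\ell$ and $B$.} Write $p:=p_{\widetilde F}\in L^1(\rho)$. By \eqref{def C} and Proposition \ref{unitary},
$$
C_F(z)=\widehat f(0)+\int\frac{s\,p(s)}{s-z}\,d\rho(s)\,.
$$
Let $z\uparrow0$. Dominated convergence and Lemma \ref{low} give $\widetilde F(0)=\widehat f(0)+\int p\,d\rho$, that is, $\widehat f(0)=\ell(\widetilde F)$. Consequently $C_F^+/\lambda=\widetilde F(0)/\lambda+\mathcal C[p]$, and \eqref{ODE 1} says that $\F Zf=B\widetilde F$ on $(0,\infty)$.

Now consider an eigenvalue $\lambda_j$. The computation leading to \eqref{commutator} gives
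$$
(L_u-\lambda_j)Z\phi_j=-\phi_j+\widehat{\phi_j}(0)\,\Pi u\,,\qquad\widehat{\phi_j}(0)=-v(\lambda_j)/\lambda_j=|\lambda_j|^{-1/2}\,.
$$
So $(\F Z\phi_j)(s)=\widehat{\phi_j}(0)v(s)/(s-\lambda_j)$ for $s\ne\lambda_j$. By \eqref{Green} and the definition of $x_j$, $\la Z\phi_j|\phi_j\ra=-\frac1{2|\lambda_j|}-ix_j$. Using \eqref{Green} once more, we obtain
$$
\la Zf|\phi_j\ra=\Big(\frac1{2|\lambda_j|}-ix_j\Big)\widetilde F(\lambda_j)+\frac{v(\lambda_j)}{\lambda_j}\Big(\ell(\widetilde F)+\int_{s\ne\lambda_j}\frac{s\,p(s)}{s-\lambda_j}\,d\rho(s)\Big)\,.
$$
By \eqref{C lambda}, the last bracket equals $\widetilde F(0)-p(\lambda_j)+\lambda_j\mathcal C[p](\lambda_j)$. Also $v(\lambda_j)p(\lambda_j)/\lambda_j=\widetilde F(\lambda_j)/|\lambda_j|$. Hence $\la Zf|\phi_j\ra=(B\widetilde F)(\lambda_j)$.

We have shown that $B$ extends $\F Z\F^{-1}$. Since $Z-1$ is onto and $B-1$ is injective, the two operators are equal.
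\end{proof}

\begin{proof}[Proof of Theorem \ref{bijection} and Theorem \ref{reconstruction}]
{\em Injectivity.} The semigroup $e^{\xi Z}$ is left translation in the Fourier variable. By Proposition \ref{direct}, for $\xi\ge0$,
$$
\widehat u(\xi)=\widehat{e^{\xi Z}\Pi u}(0)=\ell(e^{\xi B}v)\,.
$$
This is \eqref{inversion}. Since $u$ is real, it shows that $\Phi(u)$ determines $u$. Multiplying by $e^{iz\xi}$ and integrating over $\xi>0$ gives $\Pi u(z)=\ell((-iz-B)^{-1}v)$, which is the second assertion of Theorem \ref{reconstruction}.

{\em Surjectivity.} Let $\mathbf s\in\mathfrak S$, and let $u$ and $\mathcal W$ be given by Proposition \ref{realization}. We mark the objects attached to $\Phi(u)$ with a sharp. By Propositions \ref{unitary} and \ref{direct}, the unitary operator $U:=\F\mathcal W$ maps $\D$ onto $\D^\sharp$ and satisfies
$$
U\Lambda=\Lambda^\sharp U\,,\qquad UB=B^\sharp U\,,\qquad Uv=v^\sharp\,,\qquad\ell^\sharp\circ U=\ell\,.
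$$
The first identity shows that $\rho^\sharp=\rho$ and that $U$ is multiplication by a function $\omega$ with $|\omega|=1$. The third gives $\omega(\lambda_j)=1$ and $\beta^\sharp=\omega\beta$. In particular $p^\sharp_{Uf}=p_f$ for $f\in\D$, so the fourth identity gives $(Uf)(0)=f(0)$.

Since $U\D=\D^\sharp$, $\omega$ is locally $H^1$ on $(0,\infty)$. By \eqref{def B}, the identity $UB=B^\sharp U$ now reduces to $\omega'=0$ and $x_j^\sharp=x_j$. So $\omega$ is constant on $(0,\infty)$. If $a=\infty$, taking $f=b_\infty$ in $(Uf)(0)=f(0)$ gives $\omega=1$. If $a\in\R$, then $\beta(\lambda)\log\lambda\to1$ as $\lambda\downarrow0$, while $\beta^\sharp(\lambda)\log\lambda$ tends to $1$ or to $0$. Again $\omega=1$. Hence $\Phi(u)=\mathbf s$.

{\em Continuity of $\Phi$.} By Lemma \ref{low}, $\Phi^{-1}(\mathfrak S_{\rm gen})$ is open and dense. Let $u_n\to u$ in this set. Then $a_n\to a$, and the eigenvalues stay away from $0$. Since $L_{u_n}\to L_u$ in the norm resolvent sense, $N$ is eventually constant, the $\lambda_j$ converge, and the $\phi_j$ converge in $H^1_+$. As $\widehat{\phi_j}=\widehat{u\phi_j}/(\xi-\lambda_j)$, the $x_j$ converge as well.

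For each $\lambda>0$, $m_\lambda$ and $M_{\lambda-i0}$ converge in $X$. By Lemmas \ref{gauge} and \ref{low}, $\beta_n$ and $C_{u_n}^+$ thus converge pointwise and boundedly. For $F\in Y$, the transforms $\F_n\Pi F$ converge pointwise and have constant norm. Hence $\F_n\to\F$ strongly, where we identify $\K_n$ with $L^2(0,\infty)\oplus\C^N$. It follows that $\beta_n$ and $\F_nZ\Pi u_n$ converge in $L^2(0,\infty)$, and that $P_{u_n}^+$ converges in $L^2(0,1)$.

Now \eqref{ODE 1} gives the convergence of $\beta_n$ in $H^1(1,\infty)$. The second part of Lemma \ref{singular ODE}, applied in turn to the two equations \eqref{y1 y2}, gives that of $\beta_n-E_{a_n}$ in $H^1(0,1)$. So $\Phi(u_n)\to\Phi(u)$.

{\em Continuity of $\Phi^{-1}$.} Let $\mathbf s_n\to\mathbf s$ in $\mathfrak S_{\rm gen}$, and let $u_n$ and $u$ be the corresponding potentials. Identify each $\D_n$ with $\C\oplus\D_0$ by means of $b_{a_n}$. By \eqref{def B} and \eqref{B b_a}, the operators $B_n$, the forms $\ell_n$ and the inclusions $\D_n\subset\K$ converge in norm on this fixed space. Therefore $v_n\to v$ and $B_nv_n\to Bv$ in $\K$, while $(1-B_n)^{-1}$ and $\ell_n\circ(1-B_n)^{-1}$ converge in norm. By the Trotter--Kato theorem, for each $\xi\ge0$,
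$$
\widehat{u_n}(\xi)=\ell_n\big((1-B_n)^{-1}e^{\xi B_n}(1-B_n)v_n\big)\longrightarrow\widehat u(\xi)\,.
$$
In addition, $\|\widehat{u_n}\|_{H^1(0,\infty)}^2=\|v_n\|_\rho^2+\|B_nv_n\|_\rho^2$ converges to $\|\widehat u\|^2_{H^1(0,\infty)}$. Hence $\widehat{u_n}\to\widehat u$ in $H^1(0,\infty)$, that is, $u_n\to u$ in $L^{2,1}_r$.
\end{proof}

\section{Benjamin--Ono flow and scattering data}\label{dynamics}

We use the explicit formula of \cite{Ge}, in the following form. For real $u_0\in H^1(\R)$, let $Z_t:=Z+2itL_{u_0}$, with domain
$$
\{f\in L^2_+\,:\,e^{it\xi^2}\widehat f\in H^1(0,\infty)\}\,.
$$
This is a bounded skew-adjoint perturbation of $e^{-it\xi^2}\partial_\xi e^{it\xi^2}$. So it generates a contraction semigroup, and the functions $f\in{\rm Dom}(Z)$ with compactly supported Fourier transform form a core. The formula states that the solution of \eqref{BO} satisfies
\begin{equation}\label{explicit}
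\Pi u(t,z)=\widehat{f_{t,z}}(0)\,,\qquad f_{t,z}:=(-iz-Z_t)^{-1}\Pi u_0\,,\qquad\im z>0\,.
\end{equation}
It is proved in \cite{Ge} for $u_0\in H^2(\R)$. It extends to $H^1(\R)$ since both sides are continuous in $u_0\in H^1(\R)$, the left one by \cite{Tao}.

\begin{proof}[Proof of Corollary \ref{flow}]
The first assertion follows from Theorems \ref{bijection} and \ref{high frequency}. Let $u_0\in H^1(\R)\cap L^{2,1}_r$, so that $\lambda\beta\in L^2$. Let $U_t$ be the unitary operator on $\K$ which multiplies by $e^{it\lambda^2}$ on $(0,\infty)$ and is the identity on $\C^N$. For $h\in\D$ with $\Lambda h\in\K$, one has $U_th-h\in\D_0$. In particular,
$$
\mathbf s_t:=\big(e^{it\lambda^2}\beta,(\lambda_j,x_j-2\lambda_jt)_j\big)
$$
belongs to $\mathfrak S$, with the same $a$ and the same space $\D$. Denote by $B_t$, $\ell_t$ and $v_t=U_tv$ the objects attached to $\mathbf s_t$. For $h$ as above, \eqref{def B} gives
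$$
B_tU_th=U_t(B+2it\Lambda)h\,,\qquad\ell_t(U_th)=\ell(h)\,.
$$
By Propositions \ref{unitary} and \ref{direct}, it follows that
$$
B_tU_t\F f=U_t\F Z_tf\,,\qquad\ell_t(U_t\F f)=\widehat f(0)
$$
for $f$ in the above core. Since $B_t$ is closed and both linear forms are continuous for the graph norms, these identities hold on the whole domain of $Z_t$. Therefore $U_t\F f_{t,z}=(-iz-B_t)^{-1}v_t$, and \eqref{explicit} becomes
$$
\Pi u(t,z)=\ell_t\big((-iz-B_t)^{-1}v_t\big)\,.
$$
By Theorem \ref{reconstruction}, $u(t)=\Phi^{-1}(\mathbf s_t)$.
\end{proof}

\appendix

\section{A singular differential equation}\label{Hardy}

\begin{lemma}\label{singular ODE}
Let $0<\e<1$, and let $q_*$ be a bounded function on $(0,1]$ which tends to $0$ at $0$. Let $q$ be continuous with $|q|\le q_*$, and let $r\in L^2(0,1)$. Suppose that $y\in H^1_{\rm loc}((0,1])$ satisfies
$$
y'+\frac q\lambda\,y=r\,,\qquad|y(\lambda)|\le C\lambda^\e\,.
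$$
Then $y/\lambda$ and $y'$ belong to $L^2(0,1)$.

Suppose further that $(y_n,q_n,r_n)$ satisfy the same hypotheses, with the same $C$, $\e$ and $q_*$. If $y_n\to y$ and $q_n\to q$ pointwise and $r_n\to r$ in $L^2(0,1)$, then $y_n/\lambda\to y/\lambda$ and $y_n'\to y'$ in $L^2(0,1)$.
\end{lemma}

\begin{proof}
Choose $\lambda_0$ such that $q_*\le\e/2$ on $(0,\lambda_0)$. For $0<t<\lambda<\lambda_0$, variation of constants gives
$$
|y(\lambda)|\le(\lambda/t)^{\e/2}|y(t)|+\int_t^\lambda(\lambda/s)^{\e/2}|r(s)|\,ds\,.
$$
Letting $t\to0$, we obtain
$$
\frac{|y(\lambda)|}\lambda\le\int_0^1\sigma^{-\e/2}|r(\lambda\sigma)|\,d\sigma\,.
$$
By Minkowski's inequality, the right side is a bounded linear function of $|r|$ in $L^2(0,\lambda_0)$, since $\e/2+1/2<1$. So $y/\lambda\in L^2(0,1)$, and $y'\in L^2(0,1)$ by the equation.

In the second assertion, the same bound dominates $|y_n|/\lambda$ on $(0,\lambda_0)$ by a sequence which converges in $L^2$. On $(\lambda_0,1)$ these functions are uniformly bounded. Dominated convergence gives $y_n/\lambda\to y/\lambda$ in $L^2(0,1)$, and the equation gives the convergence of the derivatives.
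\end{proof}

\end{document}
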